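\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\bias}{bias}

\title{Constant versus Linear Communication Complexity\\ with Four-Party Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shared entanglement can reduce the communication that distant parties need to evaluate a function of their inputs. With two parties the saving is at most exponential, so a constant cost with entanglement implies a constant cost without it. \citet{bannink} asked whether this fails for some fixed number of parties and, more sharply, whether XOR games with perfect entangled strategies can have vanishing classical bias. In this paper, we answer both questions with the largest possible separation. We construct a total Boolean function of four $N$-bit inputs that can be computed with 192 classical bits given entanglement, but requires $\Omega(N)$ bits without it. The lower bound persists for quantum communication assisted by unlimited EPR pairs and GHZ states. We derive it from four-player XOR games with $N$-bit questions, entangled bias one and classical bias $2^{-\Omega(N)}$. This rate is optimal up to the constant in the exponent, and no such games exist with fewer players.
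\end{abstract}

\section{Introduction}\label{sec:intro}

Entanglement cannot transmit information, yet it can substitute for communication in a distributed computation \citep{cleve}. A basic tool for measuring this effect is the XOR game. Each of several players receives a question and answers with a sign, and the players win if the product of their answers equals a prescribed function of the questions. The bias of a strategy is its probability of winning minus its probability of losing. For example, in the three-player game of \citet{mermin}, players who share a Greenberger--Horne--Zeilinger (GHZ) state always win, whereas the best classical bias is $1/2$. A perfect entangled strategy gives a protocol in which each player sends one bit, and a small classical bias gives a lower bound on classical communication.

Much is known about the size of these gaps. \citet{tsirelson} showed that for two players the ratio of the entangled and classical biases is bounded by Grothendieck's constant. \citet{linial} and \citet{shizhu} deduced that $c$ bits of two-party communication with entanglement can be simulated with $2^{O(c)}$ bits without it. \citet{perez} proved that the ratio is unbounded for three players, and \citet{brietvidick} improved their bound. In both constructions the entangled bias itself tends to zero, and \citet{brietvidick} asked whether this can be avoided. In communication complexity, \citet{bdht} obtained a saving of a factor $\log k$ with $k$ parties. More recently, \citet{hasegawa} found relations, with long outputs, that need no communication given entanglement and linear communication without it. \citet{anselm} obtained an exponential one-way separation for a total function, and \citet{chakraborty} obtained an exponential advantage from multipartite entanglement.

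None of these results gives a Boolean function of a fixed number of parties whose cost is bounded with entanglement and unbounded without it. \citet{bannink} posed this problem, and asked whether there are XOR games with a fixed number of players, entangled bias one and classical bias tending to zero. They ruled out several classes of games, including those with independent questions. \citet{bblv} had already ruled out all strategies based on GHZ states shared among subsets of the players. \citet{wattshelton} ruled out three players, by showing that every perfect three-player game can be won with a GHZ state. With more players, there are perfect games that the standard GHZ strategies cannot win; see \citet{watts} for six players and, in the commuting-operator model, \citet{tang} for four. These are individual games and give no asymptotic separation.

In this paper, we show that with four parties the separation is as large as the input length permits. The players receive $x$, $y$, $x+y$ and $x+\Lambda y$, where $x$ and $y$ belong to a finite abelian $2$-group and $\Lambda$ is an automorphism, and they must evaluate a bilinear form in $(x,y)$. Entangled players do this by measuring Weyl operators, whose commutation relations are described by an alternating form $\omega$. We prove that any classical strategy with bias $\delta$ yields, on a subgroup of index polynomial in $1/\delta$, a way of writing $\omega=S-S\T$ with $S$ compatible with $\Lambda$. We then design the group so that this is impossible on every subgroup of subexponential index. The first step follows the proof of the inverse theorem for the Gowers $U^3$ norm \citep{gowers,samorodnitsky,greentao} and uses the polynomial Freiman--Ruzsa theorem of \citet{ggmt}. The second adapts the idea of \citet{gelfand} that a pair of commuting operators can encode an arbitrary tuple of matrices.

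We proceed as follows. Section~\ref{sec:construction} constructs the game and its entangled strategy, and Section~\ref{sec:classical} bounds the classical bias. Section~\ref{sec:comm} applies these results to communication complexity, and Section~\ref{sec:final} lists what remains open. All proofs are given in the supplementary material.

\section{Construction and entangled strategy}\label{sec:construction}

A four-player XOR game $G$ consists of a distribution on questions $(q_1,\dots,q_4)$ and a target $s(q_1,\dots,q_4)\in\{\pm1\}$. Its classical and entangled biases are
\[
\bias(G)=\max\,\E\Big[s\prod_{i=1}^4 f_i(q_i)\Big],\qquad
\bias^*(G)=\sup\,\E\Big[s\,\langle\psi|\bigotimes_{i=1}^4 M_i(q_i)\ket{\psi}\Big].
\]
Here the $f_i$ take values in $[-1,1]$, $\ket\psi$ is a finite-dimensional four-party state, and the $M_i(q_i)$ are Hermitian contractions.

We write $e(\theta)=\exp(2\pi i\theta)$. A \emph{form} on an abelian group $V$ is a biadditive map $B:V\times V\to\mathbb{R}/\Z$, and $B\T(u,v)=B(v,u)$. A form is symmetric if $B=B\T$ and alternating if $B(v,v)=0$ for all $v$. A \emph{splitting} of an alternating form $\omega$ is a form $\beta$ with $\beta-\beta\T=\omega$. On a finite group a splitting always exists: write $V$ as a direct sum of cyclic groups with generators $g_i$, and put
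\[
\beta\Big(\sum_i u_ig_i,\sum_j v_jg_j\Big)=\sum_{i<j}u_iv_j\,\omega(g_i,g_j).
\]
Throughout, $d=22$, $m=2^{d+1}$, and $n$ is a positive multiple of $16$.

\subsection{A rigid family of matrices}

Let $\Omega_0,\dots,\Omega_d$ be alternating $n\times n$ matrices over $\F_2$, that is, symmetric matrices with zero diagonal. Let $\Omega_0$ be invertible, and put $A_a=\Omega_0^{-1}\Omega_a$. We require the following property.

\begin{assumption}\label{as:rigid}
Rigidity: there is no matrix $Q\in\F_2^{n\times n}$ such that
\[
\rank(Q+Q\T+\Omega_0)\le n/256
\quad\text{and}\quad
\rank(A_a\T Q+QA_a)\le n/256\quad\text{for all } a=1,\dots,d.
\]
\end{assumption}

Intuitively, the second condition should force $Q$ to be close to a multiple of $\Omega_0$. Then $Q+Q\T$ is close to zero, which contradicts the first condition. The next lemma, proved in Section~\ref{pf:rigid}, shows that random matrices behave in this way.

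\begin{lemma}\label{lem:rigid}
Fix an invertible alternating $\Omega_0$, and let $\Omega_1,\dots,\Omega_d$ be independent uniformly random alternating matrices. Then Assumption~\ref{as:rigid} holds with probability at least $1-2^{-n^2/32}$.
\end{lemma}

From now on we fix a family satisfying Assumption~\ref{as:rigid}. We lift each $\Omega_a$ to an antisymmetric integer matrix, which we denote by the same symbol.

\subsection{The group of questions}

Consider the commutative ring
\[
R=\Z[\zeta,t]/(\zeta^2+\zeta+1,\;t^{d+1}),
\]
which has the $\Z$-basis $\{t^b,\zeta t^b:0\le b\le d\}$. Let $\tau_b(r)$ be the coefficient of the basis element $t^b$ in $r$. On $R^n$ define
\begin{equation}\label{eq:omega}
\omega(p,q)=\sum_{a=0}^{d}2^{-a-1}\,\tau_{d-a}\big(p\T\Omega_a q\big)\pmod 1 .
\end{equation}
Let $V$ be the quotient of $R^n$ by $\{p:\omega(p,\cdot)=0\}$, and let $\Lambda$ be multiplication by $\zeta+t$. We regard $\Z^n$ as a subgroup of $R^n$, and use the same letter for a vector and its class in $V$. The properties we need are collected below and proved in Section~\ref{pf:module}.

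\begin{lemma}\label{lem:module}
The group $V$ is an $R$-module and $\omega$ descends to a form on $V$. Moreover:
\begin{enumerate}
\item[(a)] $\omega(ru,v)=\omega(u,rv)$ and $\omega(v,rv)=0$ for all $r\in R$ and $u,v\in V$;
\item[(b)] $mV=0$, and $|V|=2^N$ with $n\le N\le1058n$;
\item[(c)] $\Lambda$ and $1-\Lambda$ are automorphisms of $V$, and $t$ acts on $V$ as an integer polynomial in $\Lambda$;
\item[(d)] if $0\le a\le d$ and $u,u'\in\Z^n$ satisfy $u'\equiv A_au\pmod 2$, then $2^at^{d-a}u=t^du'$ in $V$;
\item[(e)] $\omega(t^du,v)=\frac12u\T\Omega_0v \pmod 1$ for all $u,v\in\Z^n$.
\end{enumerate}
\end{lemma}

Part (d) is the purpose of the construction. It stores all the matrices $A_a$ in the two commuting operators $2$ and $t$. Multiplication by $2$ is respected by every form, so compatibility with the single operator $\Lambda$ will imply compatibility with the whole family. The element $\zeta$ serves only to make $\Lambda$ and $1-\Lambda$ invertible.

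\subsection{The game}

By Lemma~\ref{lem:module}(a), both $\omega(u,v)$ and $-\omega(u,\Lambda v)$ are alternating. Let $\beta_4$ be a splitting of the first and $\beta_3$ a splitting of the second, and define
\begin{gather*}
C(x,y)=\beta_3(x,y)+\beta_4(x,\Lambda y),\\
\beta_1(u,v)=-\beta_3(u,v)-\beta_4(u,v),\qquad
\beta_2(u,v)=-\beta_3(u,v)-\beta_4(\Lambda u,\Lambda v).
\end{gather*}
We have $\beta_3(y,x)=\beta_3(x,y)+\omega(x,\Lambda y)$ and $\beta_4(y,\Lambda x)=\beta_4(\Lambda x,y)-\omega(x,\Lambda y)$. Adding these gives
\begin{equation}\label{eq:flip}
C(y,x)=\beta_3(x,y)+\beta_4(\Lambda x,y).
\end{equation}

In the game $G_n$, the referee draws $(x,y)$ uniformly from the pairs in $V^2$ with $C(x,y)\in\{0,1/2\}$. The questions and the target are
\begin{equation}\label{eq:questions}
(q_1,q_2,q_3,q_4)=(x,\;y,\;x+y,\;x+\Lambda y),\qquad s=e(C(x,y)).
\end{equation}

The entangled strategy is of stabilizer type \citep{gottesman}. Player $i$ holds a copy of $\mathbb{C}^V$ and uses the Weyl operators $W_i(u)\ket v=e(\beta_i(u,v))\ket{u+v}$. The shared state is
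\[
\ket\psi=\frac1{|V|}\sum_{x,y\in V}e(C(x,y))\,\ket{x}\ket{y}\ket{x+y}\ket{x+\Lambda y}.
\]
The following two statements are proved in Section~\ref{pf:quantum}.

\begin{lemma}\label{lem:quantum}
Suppose that player $i$ measures $W_i(q_i)$ on her share of $\ket\psi$ and obtains the eigenvalue $e(\theta_i)$. Then $2m\theta_i=0$ in $\mathbb{R}/\Z$. If the questions have the form \eqref{eq:questions} for any $x,y\in V$, then $\theta_1+\theta_2+\theta_3+\theta_4=-C(x,y)$ with probability one.
\end{lemma}

\begin{corollary}\label{cor:perfect}
The game $G_n$ can be won with certainty using $\ket\psi$ and one four-qubit GHZ state.
\end{corollary}

\section{Bounding the classical bias}\label{sec:classical}

\subsection{From classical strategies to balanced splittings}

Call a form $S$ on a subgroup $W\le V$ \emph{balanced} if $S(\Lambda u,v)=S(u,\Lambda v)$ whenever $u,v,\Lambda u,\Lambda v\in W$. If $\omega$ had a balanced splitting $S$ on all of $V$, we could choose $\beta_4=S$ and $\beta_3(u,v)=-S(u,\Lambda v)$. This would give $C=0$ and a trivial game. On a group of odd order, $S=\omega/2$ is such a splitting, which explains why we work with a $2$-group.

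We need an approximate converse, valid even for exponentially small bias. The following lemma provides it and is proved in Section~\ref{pf:inverse}. It does not use the particular structure of $V$.

\begin{lemma}\label{lem:inverse}
There is a constant $K$, depending only on $m$, with the following property. Let $V$ be a finite abelian group with $mV=0$, let $\Lambda$ and $1-\Lambda$ be automorphisms of $V$, and let $D$ be a form on $V$. Let $f_1,\dots,f_4:V\to\mathbb{C}$ be bounded by one in modulus, and suppose that
\[
\delta=\big|\E_{x,y\in V}\,e(D(x,y))f_1(x)f_2(y)f_3(x+y)f_4(x+\Lambda y)\big|>0 .
\]
Then there are a subgroup $W$ of index at most $(2/\delta)^K$ and a symmetric form $B$ on $W$ such that
\begin{equation}\label{eq:sym}
D(h,k)+B(h,\Lambda k)=D(k,h)+B(k,\Lambda h)\qquad\text{whenever } h,k,\Lambda h,\Lambda k\in W.
\end{equation}
\end{lemma}

When $D=C$, identity \eqref{eq:flip} shows that $\beta_4+B$ is a balanced splitting of $\omega$ on $W$.

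\begin{remark}
The symmetry of $B$ is where classical and entangled players differ. The multiplicative derivatives of a scalar function commute. The Weyl operators do not commute, and the form describing their derivatives need not be symmetric.
\end{remark}

\subsection{Absence of balanced splittings}

Assumption~\ref{as:rigid} excludes balanced splittings on all large subgroups, as we show in Section~\ref{pf:nosplit}.

\begin{lemma}\label{lem:nosplit}
If the restriction of $\omega$ to a subgroup $W\le V$ has a balanced splitting, then $[V:W]\ge2^{n/2^{16}}$.
\end{lemma}

Combining the last two lemmas gives our first main result, which is proved in Section~\ref{pf:game}.

\begin{theorem}\label{thm:game}
There is an absolute constant $c>0$ such that, for every positive multiple $n$ of $16$, the four-player XOR game $G_n$ has questions of $N$ bits, where $n\le N\le1058n$, and
\[
\bias^*(G_n)=1,\qquad \bias(G_n)\le2^{24-cn}.
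\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:game} is optimal in two respects. First, every four-player XOR game with $N$-bit questions has classical bias at least $2^{-4N}$. Indeed, the players can fix a most likely tuple of questions and a correct answer to it, and each can answer at random on any other question. Second, a three-player XOR game with entangled bias one has a perfect GHZ strategy \citep{wattshelton}, and therefore has classical bias at least $1/2$ \citep{bannink}. Adding idle players extends Theorem~\ref{thm:game} to any larger number of players.
\end{remark}

\section{Four-party communication complexity}\label{sec:comm}

We now turn to the number-in-hand model. Each party sees only her own input, classical messages are broadcast, and the cost is the worst-case total length of all messages. Define the total function $F_n:V^4\to\{0,1\}$ by
\[
F_n(x,y,z,w)=1\quad\Longleftrightarrow\quad z=x+y,\quad w=x+\Lambda y,\quad C(x,y)=0 .
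\]
Each input is an $N$-bit string, so $F_n$ can be computed with $4N$ bits of communication. A GHZ state on a subset of the parties is a state $r^{-1/2}\sum_{j=1}^r\ket j\cdots\ket j$, of any dimension $r$. EPR pairs are the case of two parties. The following theorem is proved in Section~\ref{pf:comm}.

\begin{theorem}\label{thm:comm}
The functions $F_n$ have the following properties.
\begin{enumerate}
\item[(a)] With $O(N)$ shared entangled qubits, $F_n$ can be computed in one round in which each party sends $48$ classical bits. The protocol always accepts when $F_n=1$, and accepts with probability at most $1/4$ when $F_n=0$.
\item[(b)] Every randomized protocol with shared randomness that computes $F_n$ with error at most $1/3$ communicates $\Omega(N)$ bits, regardless of the number of rounds.
\item[(c)] The bound $\Omega(N)$ continues to hold if the parties may send qubits and every subset of them shares a GHZ state of arbitrary dimension.
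\end{enumerate}
\end{theorem}

Thus no function of the entanglement-assisted cost bounds the randomized cost, in contrast with the two-party case. Part (c) shows in addition that the type of entanglement matters. For $F_n$, unlimited EPR pairs and GHZ states save at most a constant factor over sending the inputs, while two copies of $\ket\psi$ and shared randomness reduce the cost to a constant.

\section{Final remarks}\label{sec:final}

We have shown that four-party entanglement can reduce the communication complexity of a total Boolean function from linear to constant. We have also shown that the classical bias of a perfect four-player XOR game can be exponentially small in the length of the questions.

Several questions remain. The matrices $\Omega_a$ are chosen at random. Almost every choice works, but we have no deterministic construction. The constant $c$ is very small, because the exponent in the polynomial Freiman--Ruzsa theorem depends on $m=2^{23}$, and we have not tried to optimize it. Finally, although three players are excluded for perfect strategies, our argument does not decide whether three-player XOR games can have entangled bias bounded away from zero and classical bias tending to zero. Whether three parties admit an unbounded separation in communication therefore remains open.

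\clearpage
\begin{center}\Large Supplementary Material\end{center}
\setcounter{section}{0}
\renewcommand\thesection{S.\arabic{section}}

\section{Proof of Lemma~\ref{lem:rigid}}\label{pf:rigid}

\begin{proof}
All matrices in this proof are over $\F_2$. Fix $Q$ with $\rank(Q+Q\T+\Omega_0)\le n/256$, and put $M=\Omega_0^{-1}Q$. Since $A_a\T\Omega_0=\Omega_a=\Omega_0A_a$, we have
\[
A_a\T Q+QA_a=\Omega_0(A_aM+MA_a).
\]
Both $Q'=Q$ and $Q'=Q+\Omega_0$ satisfy $Q'+Q'^{\mathsf T}=Q+Q\T$, and this matrix has rank at least $255n/256$. Hence $M$ and $M+I$ both have rank greater than $n/3$.

First, put $k=n/16$. We construct $x_1,\dots,x_k$ such that $x_1,Mx_1,\dots,x_k,Mx_k$ are linearly independent. Suppose that fewer than $k$ pairs have been chosen, and let $Y$ be their span, so that $\dim Y<n/8$. The subspace $Y$ and its preimages under $M$ and $M+I$ each have dimension less than $2n/3+n/8=19n/24$. As $3\cdot2^{19n/24}<2^n$ for $n\ge16$, some $x$ lies outside all three. Then $x$ and $Mx$ are independent modulo $Y$, and we add this pair. Finally, complete the $2k$ vectors to a basis with $y_1,\dots,y_{n-2k}$.

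Second, consider the linear map $L(\Omega)=\Omega_0^{-1}\Omega M+M\Omega_0^{-1}\Omega$ on alternating matrices. The alternating forms that vanish on all pairs of basis vectors, except possibly the pairs $\{Mx_i,y_j\}$, make up a space of dimension $k(n-2k)=7n^2/128$. For such a form $\Omega x_i=0$, so $L(\Omega)x_i=\Omega_0^{-1}\Omega Mx_i$, and these vectors determine $\Omega$. The image of $L$ therefore has dimension at least $7n^2/128$.

Third, $L(\Omega_a)=A_aM+MA_a$ is uniformly distributed on this image. A matrix of rank at most $r$ is the product of an $n\times r$ and an $r\times n$ matrix, so at most $2^{n^2/128}$ matrices have rank at most $n/256$. It follows that
\[
\Pr\{\rank L(\Omega_a)\le n/256\}\le2^{-3n^2/64}.
\]
These events are independent for $a=1,\dots,22$. A union bound over $Q$ shows that Assumption~\ref{as:rigid} fails with probability at most $2^{n^2}2^{-66n^2/64}=2^{-n^2/32}$.
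\end{proof}

\section{Proof of Lemma~\ref{lem:module}}\label{pf:module}

\begin{proof}
The ring $R$ is commutative and each $\Omega_a$ is an antisymmetric integer matrix. Hence $p\T\Omega_aq$ is $R$-bilinear and vanishes when $p=q$. This gives (a) on $R^n$. In particular $\omega$ is antisymmetric and $\{p:\omega(p,\cdot)=0\}$ is an $R$-submodule. Thus $V$ is an $R$-module, $\omega$ descends to it, and (a) holds.

For $u\in\Z^n$ and $q\in R^n$, definition \eqref{eq:omega} gives
\[
\omega(2^at^{d-a}u,q)=\sum_{b=0}^{a}2^{a-b-1}\,\tau_{a-b}(u\T\Omega_bq)=\tfrac12\,\tau_0(u\T\Omega_aq)\pmod1,
\]
because the terms with $b<a$ are integers. The case $a=0$ gives (e). The right side depends only on the row vector $u\T\Omega_a$ modulo $2$. If $u'\equiv A_au$, then $u'^{\mathsf T}\Omega_0\equiv u\T\Omega_a\pmod2$. So $2^at^{d-a}u$ and $t^du'$ pair equally with every $q$, which proves (d).

Since $m\omega=0$, we have $mV=0$. Hence $|V|$ is a power of two and $|V|\le m^{2(d+1)n}=2^{1058n}$. By (e) and the invertibility of $\Omega_0$ modulo $2$, the element $t^du\in V$ determines $u$ modulo $2$, so $|V|\ge2^n$. This proves (b).

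For (c), work in $\bar R=R/mR$. The element $\zeta$ is a unit, and so is $1-\zeta$, because $(1-\zeta)(2+\zeta)=3$. Since $t$ is nilpotent, $\zeta+t$ and $1-\zeta-t$ are units. The multiplicative group $1+t\bar R$ has order $J=m^{2d}$, which is a power of $4$, so $J\equiv1\pmod3$. Therefore
\[
(\zeta+t)^J=\zeta^J(1+\zeta^{-1}t)^J=\zeta,
\]
and $t$ acts on $V$ as $\Lambda-\Lambda^J$.
\end{proof}

\section{Proof of Lemma~\ref{lem:quantum} and Corollary~\ref{cor:perfect}}\label{pf:quantum}

\begin{proof}
The operators $W_i(u)$ are unitary and satisfy $W_i(u)W_i(u')=e(\beta_i(u,u'))W_i(u+u')$. Since $mV=0$,
\[
W_i(u)^{2m}=e\big(m(2m-1)\beta_i(u,u)\big)W_i(2mu)=I .
\]
Thus $2m\theta_i=0$.

Let $(q_i)$ and $(q_i')$ be the tuples \eqref{eq:questions} for $(x,y)$ and $(x',y')$. In $\sum_i\beta_i(q_i,q_i')$, the terms in $(x,x')$ and in $(y,y')$ cancel by the choice of $\beta_1$ and $\beta_2$. Using \eqref{eq:flip}, what remains is
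\[
\beta_3(x,y')+\beta_4(x,\Lambda y')+\beta_3(y,x')+\beta_4(\Lambda y,x')=C(x,y')+C(x',y).
\]
Also $C(x',y')+C(x,y')+C(x',y)=C(x+x',y+y')-C(x,y)$. Applying the operators to each term of $\ket\psi$ and shifting the summation variables, we obtain
\[
\bigotimes_{i=1}^4W_i(q_i)\ket\psi=e(-C(x,y))\ket\psi .
\]
The product of the four measured eigenvalues is therefore $e(-C(x,y))$, which proves the lemma.

For the corollary, player $i$ applies $\mathrm{diag}(1,e(\theta_i))$ to her qubit of $(\ket{0000}+\ket{1111})/\sqrt2$. In $G_n$ we have $e(-C(x,y))=s\in\{\pm1\}$, so the state becomes $(\ket{0000}+s\ket{1111})/\sqrt2$. As in \citet{mermin}, each player measures the Pauli operator $X$ and reports the outcome. The product of the outcomes is $s$.
\end{proof}

\section{Proof of Lemma~\ref{lem:inverse}}\label{pf:inverse}

We use two known theorems. An additive quadruple in a set $\Gamma$ is a solution of $g_1+g_2=g_3+g_4$ with all $g_i\in\Gamma$.

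\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers theorem} \citep[Section~2.5]{taovu}. If a finite nonempty subset $\Gamma$ of an abelian group has at least $\varepsilon|\Gamma|^3$ additive quadruples, where $0<\varepsilon\le1/2$, then some $\Gamma'\subseteq\Gamma$ satisfies $|\Gamma'|\ge\varepsilon^{O(1)}|\Gamma|$ and $|\Gamma'+\Gamma'|\le\varepsilon^{-O(1)}|\Gamma'|$.
\item \emph{Polynomial Freiman--Ruzsa theorem} \citep[Theorem~1.1]{ggmt}. Let $\Gamma'$ be a finite nonempty subset of an abelian group annihilated by $m$, with $|\Gamma'+\Gamma'|\le L|\Gamma'|$. Then $\Gamma'$ is covered by $(2L)^{O(m^3)}$ cosets of a subgroup of size at most $|\Gamma'|$.
\end{itemize}

We also use the box inequality, which follows from two applications of Cauchy--Schwarz. If $|a|,|b|\le1$, then for any function $\Phi$,
\begin{equation}\label{eq:box}
\big|\E_{x,y}\,a(x)b(y)\Phi(x,y)\big|^4\le
\E_{x,y,h,k}\,\Phi(x+h,y+k)\overline{\Phi(x+h,y)}\,\overline{\Phi(x,y+k)}\,\Phi(x,y).
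\end{equation}
Let $\widehat V$ be the group of homomorphisms $V\to\mathbb{R}/\Z$. We write $\hat g(\xi)=\E_zg(z)e(-\xi(z))$ and $\partial_hf(z)=f(z+h)\overline{f(z)}$.

\subsection{The symmetry argument}

The following is the symmetry argument of \citet{samorodnitsky} and \citet{greentao}, in the form that we need.

\begin{lemma}\label{lem:symmetry}
Let $U\le V$, let $P$ be a form on $U$, and let $\chi\in\widehat U$, $h_1\in V$ and $f:V\to\mathbb{C}$ with $|f|\le1$. Suppose that for at least a fraction $\kappa>0$ of $h\in U$ there is $\xi_h\in\widehat V$ such that
\[
|\widehat{\partial_{h_1+h}f}(\xi_h)|\ge\kappa
\qquad\text{and}\qquad
\xi_h|_U=\chi+P(h,\cdot).
\]
Then $P$ is symmetric on a subgroup of index at most $\kappa^{-16}$ in $U$.
\end{lemma}

\begin{proof}
In the Fourier coefficient write $z=z_0+k$, with $z_0\in V$ and $k\in U$ uniform, and apply the triangle inequality in $z_0$. Averaging over $h$, we find a value of $z_0$ for which
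\[
\E_{h\in U}\big|\E_{k\in U}\,g_1(h+k)g_2(k)e(-P(h,k))\big|\ge\kappa^2,
\]
where $g_1(u)=f(z_0+h_1+u)$ and $g_2(k)=\overline{f(z_0+k)}\,e(-\chi(k))$. By Cauchy--Schwarz,
\[
\kappa^4\le\E_{h,k,k'\in U}\,g_1(h+k)\overline{g_1(h+k')}\,g_2(k)\overline{g_2(k')}\,e(-P(h,k-k')).
\]
Substitute $h=u-k-k'$. The arguments of $g_1$ become $u-k'$ and $u-k$, and
\[
P(h,k-k')=\{P(u,k)-P(k,k)\}-\{P(u,k')-P(k',k')\}+\Delta(k,k'),\qquad \Delta=P-P\T .
\]
Fixing a suitable $u$ gives functions $a,b$ bounded by one such that $|\E_{k,k'}a(k)b(k')e(-\Delta(k,k'))|\ge\kappa^4$. Now \eqref{eq:box} yields
\[
\kappa^{16}\le\E_{h,k\in U}\,e(-\Delta(h,k))=\Pr_{h\in U}\{\Delta(h,\cdot)=0\}.
\]
The subgroup $\{h:\Delta(h,\cdot)=0\}$ has the required properties.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
First, we find large Fourier coefficients of the derivatives of $f_3$ and $f_4$. Put $p^i_h(\xi)=|\widehat{\partial_hf_i}(\xi)|^2$, so that $\sum_\xi p^i_h(\xi)\le1$. Apply \eqref{eq:box} to $\Phi(x,y)=e(D(x,y))f_3(x+y)f_4(x+\Lambda y)$. Since $1-\Lambda$ is invertible, $z=x+y$ and $w=x+\Lambda y$ are independent and uniform. Hence
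\begin{align*}
\delta^4&\le\E_{h,k}\,e(D(h,k))\;
\E_z\big[\partial_hf_3(z+k)\overline{\partial_hf_3(z)}\big]\;
\E_w\big[\partial_hf_4(w+\Lambda k)\overline{\partial_hf_4(w)}\big]\\
&=\E_h\sum_{\xi\in\widehat V}p^4_h(\xi)\;p^3_h\big(-D(h,\cdot)-\xi\circ\Lambda\big).
\end{align*}
Let $\eta=\delta^4/4$. For each $h$ the map $\xi\mapsto-D(h,\cdot)-\xi\circ\Lambda$ is injective, because $\Lambda$ is invertible. So the inner sum is at most one, and the terms in which either factor is less than $\eta$ contribute at most $2\eta$. Consequently there are a set $H\subseteq V$ with $|H|\ge\eta|V|$ and a map $\varphi:H\to\widehat V$ such that, for $h\in H$,
\begin{equation}\label{eq:large}
p^4_h(\varphi(h))\ge\eta,\qquad p^3_h(\varphi'(h))\ge\eta,\qquad\text{where }\varphi'(h)=-D(h,\cdot)-\varphi(h)\circ\Lambda .
\end{equation}

Second, following \citet{gowers}, we show that the graph $\Gamma=\{(h,\varphi(h)):h\in H\}$ has many additive quadruples. Let $T_k(h)=e(-\varphi(h)(k))$ for $h\in H$, and $T_k(h)=0$ otherwise. Expanding $p^4_h$ and exchanging the two derivatives gives
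\[
\eta^2\le\E_h\,1_H(h)\,p^4_h(\varphi(h))
=\E_k\E_{z,h}\,\partial_kf_4(z+h)\overline{\partial_kf_4(z)}\,T_k(h)
=\E_k\sum_\xi p^4_k(\xi)\,\widehat{T_k}(-\xi).
\]
The last expression is at most $\E_k\max_\xi|\widehat{T_k}(\xi)|$. By H\"older's inequality,
\[
\eta^8\le\E_k\sum_\xi|\widehat{T_k}(\xi)|^4=|V|^{-3}\,\#\{\text{additive quadruples in }\Gamma\}.
\]

Third, we linearize $\varphi$. The group $V\times\widehat V$ is annihilated by $m$, and $\eta|V|\le|\Gamma|\le|V|$. The two theorems stated above give a subgroup $Z\le V\times\widehat V$ with $|Z|\le|V|$, and a set $H'\subseteq H$ with $|H'|\ge\kappa|V|$, such that the graph of $\varphi$ over $H'$ lies in a single coset of $Z$. Here $\kappa=\eta^{K_1}$, and $K_1\ge1$ depends only on $m$.

Let $V_1$ be the projection of $Z$ to $V$, and let $Z_0=\{\xi:(0,\xi)\in Z\}$. Then $|V_1|\ge|H'|\ge\kappa|V|$, so $|Z_0|=|Z|/|V_1|\le1/\kappa$. The annihilator $V_2\le V$ of $Z_0$ thus has index at most $1/\kappa$. For $h\in V_1$ and $k\in V_2$, define $B(h,k)=\xi(k)$, where $\xi$ is any element with $(h,\xi)\in Z$. This does not depend on the choice of $\xi$, and $B$ is biadditive.

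Put $U=V_1\cap V_2\cap\Lambda^{-1}V_2$, which has index at most $\kappa^{-3}$. Some coset $h_1+U$, with $h_1\in H'$, meets $H'$ in at least $\kappa|U|$ points. For $h,k\in U$ with $h_1+h\in H'$ we have
\begin{align*}
\varphi(h_1+h)(k)&=\varphi(h_1)(k)+B(h,k),\\
\varphi'(h_1+h)(k)&=\varphi'(h_1)(k)-\{D(h,k)+B(h,\Lambda k)\}.
\end{align*}

Finally, $\sqrt\eta\ge\kappa$, so by \eqref{eq:large} we may apply Lemma~\ref{lem:symmetry} twice. We apply it to $f_4$ with $P=B$, and to $f_3$ with $P(h,k)=-D(h,k)-B(h,\Lambda k)$. Let $W$ be the intersection of the two resulting subgroups. Then $B$ is symmetric on $W$, identity \eqref{eq:sym} holds, and
\[
[V:W]\le\kappa^{-35}\le(2/\delta)^{140K_1}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:nosplit}}\label{pf:nosplit}

\begin{proof}
Let $S$ be a balanced splitting of $\omega$ on $W$, and write $[V:W]=2^\rho$. The set $W'=\{v:Rv\subseteq W\}$ is an $R$-submodule contained in $W$. It is the intersection of the preimages of $W$ under the $2(d+1)=46$ basis elements of $R$, so its index is at most $2^{46\rho}$. By Lemma~\ref{lem:module}(c) and the balance of $S$,
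\begin{equation}\label{eq:tbal}
S(tu,v)=S(u,tv)\qquad\text{for all }u,v\in W'.
\end{equation}
Let $L$ be the group of vectors in $\Z^n$ whose class lies in $W'$, and let $E\le\F_2^n$ be its reduction modulo $2$. Then $E$ has codimension at most $46\rho$. We write $\bar u$ for the reduction of $u$.

First, we extract a bilinear form over $\F_2$. By Lemma~\ref{lem:module}(d) with $a=0$, the element $t^du$ depends only on $\bar u$, and $2t^du=0$. For $u,v\in L$, the value $S(t^du,v)=S(u,t^dv)$ therefore lies in $\{0,1/2\}$ and depends only on $\bar u$ and $\bar v$. It equals $\frac12Q(\bar u,\bar v)$ for an $\F_2$-bilinear form $Q$ on $E$. Extend $Q$ arbitrarily to a bilinear form on $\F_2^n$, and identify it with its matrix.

Second, for $u,v\in L$, identity \eqref{eq:tbal} and Lemma~\ref{lem:module}(e) give
\[
S(t^du,v)-S(t^dv,u)=S(t^du,v)-S(v,t^du)=\omega(t^du,v)=\tfrac12u\T\Omega_0v .
\]
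Hence $Q+Q\T+\Omega_0$ vanishes on $E\times E$.

Third, fix $a\ge1$ and let $E_a=\{\bar u\in E:A_a\bar u\in E\}$, which has codimension at most $92\rho$. For $\bar u,\bar v\in E_a$, choose lifts $u,v,u',v'\in L$ of $\bar u,\bar v,A_a\bar u,A_a\bar v$. By Lemma~\ref{lem:module}(d) and \eqref{eq:tbal},
\[
S(t^du',v)=S(2^at^{d-a}u,v)=S(u,2^at^{d-a}v)=S(u,t^dv')=S(t^du,v').
\]
Thus $Q(A_a\bar u,\bar v)=Q(\bar u,A_a\bar v)$, which means that $A_a\T Q+QA_a$ vanishes on $E_a\times E_a$.

A bilinear form that vanishes on a subspace of codimension $k$ has rank at most $2k$. All the matrices in Assumption~\ref{as:rigid} therefore have rank at most $184\rho$. That assumption forces $184\rho>n/256$, so $\rho\ge n/2^{16}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:game}}\label{pf:game}

\begin{proof}
The length of the questions is given by Lemma~\ref{lem:module}(b), and the entangled bias by Corollary~\ref{cor:perfect}. Fix a classical strategy $f_1,\dots,f_4$. For odd $j$ define
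\[
\delta_j=\big|\E_{x,y\in V}\,e(jC(x,y))f_1(x)f_2(y)f_3(x+y)f_4(x+\Lambda y)\big| .
\]
Suppose that $\delta_j>0$. Apply Lemma~\ref{lem:inverse} with $D=jC$ to obtain $W$ and $B$, and put $S=j\beta_4+B$ on $W$. Since $B$ is symmetric, $S-S\T=j\omega$. If $h,k,\Lambda h,\Lambda k\in W$, then \eqref{eq:flip}, the symmetry of $B$ and \eqref{eq:sym} give
\[
S(h,\Lambda k)-S(\Lambda h,k)=j\{C(h,k)-C(k,h)\}+B(h,\Lambda k)-B(k,\Lambda h)=0 .
\]
Choose an integer $j'$ with $jj'\equiv1\pmod m$. Then $j'S$ is a balanced splitting of $\omega$ on $W$. By Lemma~\ref{lem:nosplit}, $(2/\delta_j)^K\ge2^{n/2^{16}}$. Hence, for every odd $j$,
\[
\delta_j\le2^{1-cn},\qquad c=1/(2^{16}K).
\]

It remains to pass to the distribution of the game. The form $C$ takes values in the cyclic group $m^{-1}\Z/\Z$, so
\[
1\{C=0\}-1\{C=1/2\}=\frac2m\sum_{\substack{0<j<m\\ j\text{ odd}}}e(jC).
\]
For each $x$ the map $C(x,\cdot)$ is a homomorphism into this cyclic group, so $\Pr\{C(x,y)=0\}\ge1/m$ for uniform $x,y$. The bias of the strategy is therefore at most
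\[
\frac{\max_j\delta_j}{\Pr\{C(x,y)\in\{0,1/2\}\}}\le m\,2^{1-cn}=2^{24-cn}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:comm}}\label{pf:comm}

\begin{proof}
For (a), the parties share $\ket\psi$ and independent uniform characters $\chi,\chi'\in\widehat V$. The $2N$ random bits specifying the characters are obtained by measuring GHZ qubits. On inputs $(x,y,z,w)$, party $i$ measures $W_i$ at her own input and obtains $e(\theta_i)$. The four messages are
\[
\theta_1-\chi(x)-\chi'(x),\qquad
\theta_2-\chi(y)-\chi'(\Lambda y),\qquad
\theta_3+\chi(z),\qquad
\theta_4+\chi'(w).
\]
Each lies in $(2m)^{-1}\Z/\Z$ and takes $24$ bits. The parties accept if the sum of the messages, namely
\[
\theta_1+\theta_2+\theta_3+\theta_4+\chi(z-x-y)+\chi'(w-x-\Lambda y),
\]
is zero. If both linear equations hold, this sum equals $-C(x,y)$ by Lemma~\ref{lem:quantum}, and the answer is correct. If one of them fails, the corresponding character value is uniform on a nontrivial subgroup and independent of the other terms. The parties then accept with probability at most $1/2$. Running two independent copies in parallel, and accepting only if both accept, proves (a).

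For (b) and (c), draw the inputs from the question distribution of $G_n$. On its support $F_n=1$ exactly when $s=1$. A protocol with error at most $1/3$ thus produces a sign $o$ with $\E[s\,o]\ge1/3$. By averaging we may fix the shared randomness. In case (c), we replace each transmitted qubit by teleportation, which uses an EPR pair and two classical bits. One further bit announces the output. A protocol of cost $\ell$ therefore becomes one with at most $2^{2\ell+1}$ classical transcripts, each of which determines $o$.

Once a transcript $\pi$ is fixed, each party performs a sequence of local operations determined by $\pi$ and her own input. The probability of $\pi$ is consequently
\[
\langle\phi|\bigotimes_{i=1}^4M_i^\pi(q_i)\ket\phi,\qquad 0\preceq M_i^\pi(q_i)\preceq I,
\]
where $\ket\phi$ is the shared state. Each transcript contributes to $\E[s\,o]$ at most the largest bias attainable in $G_n$ with the state $\ket\phi$.

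In case (b) the operators are scalars, and this bias is $\bias(G_n)$. In case (c), $\ket\phi$ is a tensor product of GHZ states on subsets of the parties. For such clique-wise entangled states, \citet{bblv} proved that the bias in any XOR game is at most $K_2$ times the classical bias, where $K_2\ge1$ depends only on the number of players. In both cases Theorem~\ref{thm:game} gives
\[
\tfrac13\le2^{2\ell+1}K_2\,2^{24-cn}.
\]
Hence $\ell\ge cn/2-O(1)$, which is $\Omega(N)$ because $N\le1058n$.
\end{proof}

\end{document}
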